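\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defn}[subsection]{Definition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{conjecture}[subsection]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\tHam}{\widetilde{\mathrm{Ham}}}
\newcommand{\tphi}{\tilde\phi}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\Large\bf Spectral invariants and the $L^p$-diameter\\ of Hamiltonian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M^{2n}$ be a closed symplectic manifold with rational symplectic class. We prove that for $p>n$ the $L^p$-length of a Hamiltonian flow bounds its Floer spectral invariant, and that the threshold $n$ is sharp. Consequently, for all $p>n$ the Hamiltonian group has infinite $L^p$-diameter for $\CP^n$, for projective K3 surfaces and Calabi--Yau threefolds, and for many other simply connected manifolds. Its universal cover has infinite diameter for every such $M$. The Sobolev inequality gives these conclusions only for $p>2n$.
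\end{abstract}

\bigskip

In 1985 A.~Shnirelman discovered that any two configurations of an incompressible fluid in a three-dimensional cube are at bounded distance from each other in Arnold's $L^2$-metric \cite{Arn,Sh}. Ya.~Eliashberg and T.~Ratiu \cite{ER} found that symplectic flows behave differently. For an exact symplectic manifold with boundary, the diameter of the symplectomorphism group in the right-invariant $L^p$-metric is infinite. Their argument uses the Calabi homomorphism, which does not exist on a closed manifold.

For closed manifolds the diameter problem has been approached through the fundamental group \cite{ER,BK} and, on surfaces, through braids. The last surface, $S^2$, was treated by M.~Brandenbursky and E.~Shelukhin \cite{BS}. Neither method applies to a simply connected $M^{2n}$ with $n\ge2$. To our knowledge, the only unboundedness results in that case, even for $\CP^2$, come from the embedding $W^{1,p}\subset C^0$ and the unboundedness of Hofer's metric \cite{Po,EP1,McD}. They require $p>2n$.

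In this paper we lower the exponent from $2n$ to $n$. We show that if $[\omega]$ is a real multiple of an integral class, then the spectral invariant $c$ satisfies
$$
|c(\tphi)|\le \eps+C_\eps\|\tphi\|_p\qquad\text{for all } p>n,\ \eps>0
$$
(Theorem \ref{main}). This gives infinite $L^p$-diameter whenever the asymptotic spectral invariant descends to the Hamiltonian group, or the spectral norm is unbounded (Corollary \ref{diam}). The inequality fails on every such manifold for $p<n$. On $\CP^n$, $n\ge2$, the Entov--Polterovich quasimorphism turns out to be $L^p$-Lipschitz exactly when $p>n$. We do not settle the diameter problem for all closed manifolds, and we make no claim about the diameter for $p\le n$.

The reason for the exponent is as follows. A function with gradient in $L^p$ is bounded on a generic set of dimension less than $p$. On the other hand, we construct an $n$-dimensional set $K\subset M$ such that the spectral invariant of any Hamiltonian is controlled by its values on $K$. The construction builds on P.~Biran's decomposition \cite{Bi}, in the form proved by E.~Giroux \cite{Gi}, and on the stems of M.~Entov and L.~Polterovich \cite{EP2}. Rigidity of half-dimensional skeleta was established earlier by Floer theory in the Calabi--Yau \cite{TV} and monotone \cite{BSV} cases; see also \cite{OS} for dimension four. Here it is deduced from formal properties of $c$ alone, together with the metric bound on $K$ that the analysis requires.

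We first recall the metrics and invariants involved. We then estimate the size of Weinstein skeleta, construct $K$, and apply it to the length of flows.

\section{Right-invariant metrics and spectral invariants}

Throughout, $(M^{2n},\omega)$ is a closed connected symplectic manifold with a Riemannian metric. We call it {\it rational} if $[\omega]$ is a real multiple of an integral class.

\subsection*{The $L^p$-length of a Hamiltonian flow}

A Hamiltonian $H:[0,1]\times M\to\R$ is {\it normalized} if every $H_t$ has zero mean with respect to $\omega^n$. The $L^p$-length of its flow is $\int_0^1\|X_{H_t}\|_{L^p}\,dt$. Up to constant factors this is $\int_0^1\|\nabla H_t\|_{L^p}\,dt$.

Let $\|\phi\|_p$ be the infimum of the lengths of paths from the identity to $\phi\in\Ham(M)$. For $\tphi$ in the universal cover $\tHam(M)$, define $\|\tphi\|_p$ using only paths in the class $\tphi$. Both norms are subadditive and invariant under inversion, and they define right-invariant metrics. If $b_1(M)=0$, then $\Ham(M)$ is the identity component of the symplectomorphism group.

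\subsection*{Spectral invariants}

The displacement energy $e(X)\in[0,\infty]$ of a closed set $X$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over Hamiltonians whose time-one map moves $X$ off itself. The following properties of the spectral invariant of the class $[M]$ are all that we use from Floer theory. The sign convention is that of \cite{EP2}.

\begin{thm}\label{spec} {\rm (see \cite{Oh,Os,Us})}
Every Hamiltonian $H$ has a spectral invariant $c(H)\in\R$, with these properties.

a) One has $c(0)=0$ and $c(H+b(t))=c(H)+\int_0^1b\,dt$. If $H\le G$, then $c(H)\le c(G)$.

b) For normalized $H$ the number $c(H)=c(\tphi)$ depends only on the class $\tphi\in\tHam(M)$ of its flow. It is conjugation invariant, and $c(\tphi\tilde\psi)\le c(\tphi)+c(\tilde\psi)$.

c) For a time-independent $F\ge0$ one has $c(F)\le e(\supp F)$.
\end{thm}

The {\it asymptotic spectral invariant} is $\bar c(\tphi)=\lim_{k\to\infty}c(\tphi^k)/k$. The {\it spectral norm} $\gamma(\phi)$ is the infimum of $c(\tphi)+c(\tphi^{-1})$ over the lifts of $\phi$.

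For an induction on the dimension it is convenient to retain only three properties of $c$.

\begin{defn}
A {\rm spectral functional} on $M$ is a map $\nu$ from smooth nonnegative functions to $[0,\infty]$ such that

i) $\nu(F)\le\nu(G)$ if $F\le G$;

ii) $\nu(F+G)\le\nu(F)+\nu(G)$ if $\{F,G\}=0$;

iii) $\nu(F)\le e(\supp F)$.
\end{defn}

By Theorem \ref{spec}, $c$ is a spectral functional.

\section{Skeleta and their metric dimension}\label{skeleta}

\subsection*{The Biran--Giroux decomposition}

A Weinstein domain is a compact exact symplectic manifold whose Liouville field $Z$, defined by $i_Zd\lambda=\lambda$, is gradient-like for a Morse function having the boundary as its regular maximal level. The zeros of $Z$ are hyperbolic, and their stable manifolds are isotropic \cite{CE}. The union $\Delta$ of these stable manifolds is the {\it skeleton}.

\begin{thm}\label{giroux} {\rm (see \cite{Gi}, cf. \cite{Bi})}
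If $[\omega]$ is integral, then for large integers $k$ the manifold $M$ is symplectomorphic to the symplectic cut of a Weinstein domain along its boundary $Y$, where the Reeb flow on $Y$ is a free circle action of period $1/k$.
\end{thm}

Here is the resulting description of $M$. The quotient $D=Y/S^1$ is a symplectic submanifold of codimension two. It is connected if $n\ge2$ and finite if $n=1$. The form $\alpha'=k\lambda|_Y$ is a connection on the $\R/\Z$-bundle $Y\to D$, with curvature $\sigma=k\,\omega|_D$. The Liouville flow gives an identification
\begin{equation}\label{model}
M\setminus(\Delta\cup D)=Y\times(0,1/k),\qquad \lambda=s\alpha',\qquad Z=s\partial_s .
\end{equation}
The set $M\setminus\Delta$ is a disc bundle $\pr:M\setminus\Delta\to D$, and $s=1/k-\pi|z|^2$ in a unitary fibre coordinate $z$. The function $s$ generates the rotation of the fibres and tends to $0$ at $\Delta$. We omit pullbacks of forms by bundle projections from the notation.

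\subsection*{Tame sets}

The cells of a skeleton may accumulate on each other in a complicated way, so its covering numbers need an estimate. Embed $M$ in a Euclidean space. An {\it $(m,r)$-cell} is the image of a $C^r$ map $[0,1]^m\to M$ whose derivatives of orders $1,\dots,r$ are bounded by $1$.

\begin{defn}
A compact set $X\subset M$ is {\rm $m$-tame} if for all $\eta>0$ and $r\ge1$ there is $C$ with the following property. For each $\rho\in(0,1)$, the set $X$ lies in the $\rho$-neighbourhood of a union of at most $C\rho^{-\eta}$ $(m,r)$-cells.
\end{defn}

Finite unions, closed subsets and smooth images of $m$-tame sets are $m$-tame. For images one subdivides each cell into a bounded number of pieces, so the map need only be defined near the set. The product of an $m$-tame set with an interval is $(m+1)$-tame. The $\rho$-neighbourhood $X_\rho$ of an $n$-tame set satisfies
\begin{equation}\label{volume}
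\operatorname{vol}(X_\rho)\le C_\eta\,\rho^{\,n-\eta}\qquad\text{for every }\eta>0 .
\end{equation}

We need Yomdin's reparametrization theorem in the following form.

\begin{thm}\label{yomdin} {\rm (see \cite{Yo,Gr})}
Let $f$ be a $C^\infty$ diffeomorphism of $M$ with zero topological entropy. Given $m$ and $\eta>0$, for every sufficiently large $r$ there is $C$ such that, for all $j\ge0$, the $f^j$-image of any $(m,r)$-cell is covered by at most $Ce^{\eta j}$ $(m,r)$-cells.
\end{thm}

Indeed, the cited result covers the image of the part of a cell lying in one small Bowen ball by $O\big((C_r\operatorname{Lip}(f)^{m/r})^j\big)$ cells, where $C_r$ does not depend on $f$. The number of Bowen balls needed to cover $M$ grows subexponentially. The contribution of $C_r$ to the exponent is made small by passing to a power of $f$.

\begin{prop}\label{tame}
In the decomposition \eqref{model}, let $\Lambda\subset Y$ be $(n-1)$-tame. Then $\Delta\cup\pr(\Lambda)\cup\big(\Lambda\times(0,1/k)\big)$ is an $n$-tame subset of $M$.
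\end{prop}

\begin{proof}
The part where $s\ge1/(2k)$ is a smooth image of $\Lambda\times[0,1]$, with $|z|$ as the extra parameter. The rest lies in the Weinstein domain $W=\Delta\cup\{s\le1/(2k)\}$.

Let $f^t$ be the flow on $M$ of the field $-Z$ multiplied by a cutoff function of $s$, equal to $1$ on $W$ and to $0$ near $D$. Every forward orbit converges to a fixed point, so $f^1$ has zero topological entropy. Write $W_a$ for a regular sublevel set of the Morse function on $W$, and $\Delta_a$ for its skeleton.

First we recall why the skeleton attracts exponentially (cf. \cite{BV}):
\begin{equation}\label{attract}
\dist(f^tx,\Delta_a)\le Ce^{-\kappa t},\qquad x\in W_a,\ t\ge0,
\end{equation}
for some $\kappa>0$. Away from the zeros, the Morse function decreases at a definite rate. Hence, apart from a bounded total time, the orbit segment consists of a bounded number of stays near zeros, of successive durations $\tau_1,\dots,\tau_l$. By hyperbolicity, the $i$th stay ends within $Ce^{-b\tau_i}$ of the invariant set $\Delta_a$, where $b>0$. If $\operatorname{Lip}(f^t)\le e^{Lt}$ with $L>0$, it follows that
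$$
\dist(f^tx,\Delta_a)\le C\exp\big(-b\tau_i+L(\tau_{i+1}+\dots+\tau_l)\big),\qquad 1\le i\le l .
$$
The geometric mean of these inequalities, with weights proportional to $(1+2L/b)^i$, gives \eqref{attract}.

Next, suppose that $\Delta_a$ is $n$-tame and that $X\subset W_a$ is $(n-1)$-tame. We claim that $\Delta_a\cup\bigcup_{t\ge0}f^tX$ is $n$-tame. By \eqref{attract}, at accuracy $\rho$ we only need to cover the part with $t\le T=C(1+|\log\rho|)$. The set $\bigcup_{0\le t\le1}f^tX$ is $n$-tame. Approximate it by cells to accuracy $\rho e^{-LT}$, and apply Theorem \ref{yomdin} to each cell for $j=0,1,\dots,\lfloor T\rfloor$. This gives accuracy $\rho$ with at most
$$
C(T+1)\,e^{\eta T}(\rho e^{-LT})^{-\eta}\le C'\rho^{-B\eta}
$$
cells, where $B$ does not depend on $\eta$ or $r$. The claim follows.

When $a$ crosses a critical value, the skeleton acquires finitely many smooth discs of dimension at most $n$, together with the forward orbits of their boundary spheres. By the claim and induction over the critical values, $\Delta$ is $n$-tame. Finally, apply the claim to $W$ and $X=\Lambda\times\{1/(2k)\}$.
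\end{proof}

\section{Rigid subsets of half dimension}

We now construct the set which controls spectral invariants. Part b) below is needed only to continue the induction. As its starting point we allow $M$ to be a finite set.

\begin{thm}\label{rigid}
Let $P\to M^{2n}$ be a principal $\R/\Z$-bundle with a connection $\alpha$ such that $d\alpha=\omega$. For every $\eps>0$ there is an $n$-tame set $K\subset M$ with the following properties.

a) If $F\ge0$ vanishes near $K$, then $\nu(F)\le\eps$ for every spectral functional $\nu$.

b) There are a neighbourhood $U$ of $K$, a $1$-form $\lambda_K$ on $U$, an integer $N\ge1$ and a map $\theta:P|_U\to\R/\Z$ such that $\alpha=\lambda_K+d\theta/N$ and $K$ is invariant under the Liouville flow of $\lambda_K$.
\end{thm}

\begin{proof}
For $n=0$ take $K=M$. For $n\ge1$ use the decomposition \eqref{model}. Apply the induction hypothesis to $(D,\sigma)$, the bundle $(Y,\alpha')$ and the number $\eps/2$. Denote the resulting objects by $K'$, $U'$, $\lambda'$, $N'$, $\theta'$, and let $\ell^t$ be the local Liouville flow of $\lambda'$. Fix an even integer $m\ge4/\eps$ and put
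$$
\Lambda=\{y\in Y|_{K'} : m\theta'(y)=0\},\qquad
K=\Delta\cup K'\cup\big(\Lambda\times(0,1/k)\big).
$$
Thus $K$ consists of the skeleton and of a star with $mN'$ rays in each fibre over $K'$. The set $\Lambda$ is the preimage of $K'$ in a finite covering of $U'$, so it is $(n-1)$-tame. By Proposition \ref{tame}, $K$ is $n$-tame.

\medskip
\noindent{\it Product coordinates.}
Since $K'$ is invariant, the map
$$
w(x)=\ell^{\,\log s(x)}(\pr\, x)\in D
$$
is defined on an open neighbourhood $V$ of $\pr^{-1}(K')$, and $w^{-1}(K')=\pr^{-1}(K')$. A Liouville form vanishes on its own Liouville field, so $w^*\lambda'=s\lambda'$. Therefore on $V\setminus D$
\begin{equation}\label{product}
\lambda=w^*\lambda'+\frac{s\,d\theta'}{N'},\qquad
\omega=w^*\sigma+\frac{ds\wedge d\theta'}{N'} .
\end{equation}
In particular, functions of $w$ Poisson commute with functions of $(s,\theta')$.

\medskip
\noindent{\it Reduction of $\nu$ to $D$.}
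This step is a variant of the symplectic reduction of quasi-states \cite{Bo}. For $f\ge0$ on $D$ set
$$
\nu_D(f)=\sup_\beta\ \nu\big(\beta(s)\,f\circ\pr\big),
$$
where $\beta$ runs over smooth functions with values in $[0,1]$ which vanish near $s=0$. We check that $\nu_D$ is a spectral functional on $(D,\sigma)$.

Property i) is clear. From $\omega=ds\wedge\alpha'+s\sigma$ we get
$$
\{f\circ\pr,s\}=0,\qquad \{f\circ\pr,g\circ\pr\}=s^{-1}\{f,g\}\circ\pr,
$$
which gives ii). For iii), let the flow of $h_t$ displace $\supp f$, where $\min h_t=0$. Take $\beta_1(s)\in[0,1]$ equal to $s$ near $\supp\beta$ and to $0$ near $s=0$. The flow of $\beta_1(s)\,h_t\circ\pr$ preserves $s$, and it covers the flow of $h_t$ where $s\in\supp\beta$. Hence it displaces the support of $\beta(s)\,f\circ\pr$. The oscillation of this Hamiltonian is at most that of $h_t$, which proves iii).

\medskip
\noindent{\it Proof of a).}
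Let $F\ge0$ vanish near $K$, and put $A=\max F$. Choose $\delta>0$ with $\supp F\subset\{s\ge\delta\}$. Let $\beta(s)\in[0,1]$ be equal to $1$ for $s\ge\delta/2$ and to $0$ for $s\le\delta/4$.

The values of $(s,\theta')$ on $\supp F\cap\pr^{-1}(K')$ form a compact subset of the open region
$$
\{\delta/2<s<1/k,\ m\theta'\ne0\}.
$$
Choose $g(s,\theta')\in[0,1]$ compactly supported in this region and equal to $1$ near that subset. Then choose $\chi:D\to[0,1]$ equal to $1$ near $K'$. If $\supp\chi$ is close enough to $K'$, then $\chi(w)$ extends by zero to a smooth function on $\{s\ge\delta/4\}$. Moreover, by compactness, $g=1$ at every point of $\supp F$ where $\chi(w)\ne0$. Put
$$
F_0=A\,\beta(s)\,(1-\chi(w)),\qquad F_1=A\,\chi(w)\,g(s,\theta').
$$
These are smooth functions on $M$, and $F\le F_0+F_1$. Near $\supp F_1$ we have $\beta=1$, so $\{F_0,F_1\}=0$ by \eqref{product}.

The function $F_0$ vanishes near $\Delta\cup\pr^{-1}(K')$. Thus $F_0\le\beta(s)\,f\circ\pr$ for some $f\ge0$ vanishing near $K'$, and
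$$
\nu(F_0)\le\nu_D(f)\le\eps/2 .
$$
Split $F_1=F_++F_-$ according to the parity of $j$ in the condition $j/m<\theta'<(j+1)/m$. The two summands have disjoint supports. Each support is displaced by the rotation which adds $1/m$ to $\theta'$. This rotation is generated by the function $s/(mN')$, modified to be constant near $\Delta$. Hence $\nu(F_\pm)\le1/m$, and
$$
\nu(F)\le\nu(F_0)+\nu(F_+)+\nu(F_-)\le\eps/2+2/m\le\eps .
$$

\medskip
\noindent{\it Proof of b).}
We may change $\alpha$ by any closed $1$-form $\xi$ on $M$. Indeed, if $i_X\omega=\xi$, then the time-one flow of the horizontal lift of $X$ pulls $\alpha$ back to $\alpha+\xi$. This flow covers a symplectomorphism, and the theorem is invariant under such isomorphisms.

The connection $\alpha-\lambda$ over $M\setminus D$ is flat. Its holonomy $h:H_1(M\setminus D)\to\R/\Z$ equals $\pm1/k$ on the meridians of $D$, so $kh$ factors through $H_1(M)$. A further multiple of $h$ is then the reduction of a real cohomology class of $M$. After changing $\alpha$ by a closed form, we may therefore assume that $N_0h=0$ for some $N_0\ge1$. This means that
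$$
\alpha=\lambda+d\theta_0/N_0\qquad\text{for some }\ \theta_0:P|_{M\setminus D}\to\R/\Z .
$$

It remains to remove the singularity of $\lambda$ along $K'$. Let $N$ be a common multiple of $N_0$ and $kmN'$, and put $q=N/(kN')$. As $m$ divides $q$, the map $q\theta'$ vanishes on the rays of $K$. Near the rays it lifts to a real function $\tau$ vanishing on them. Take $\beta_2(s)$ equal to $0$ for $s\le1/(2k)$ and to $1$ for $s\ge2/(3k)$. For a small neighbourhood $U$ of $K$, define $\psi:U\setminus D\to\R/\Z$ by
$$
\psi=0\ \text{ near }\Delta,\qquad \psi=\beta_2(s)\tau\ \text{ near the rays},\qquad \psi=q\theta'\ \text{ near }K' .
$$
These formulas agree on the overlaps. Set
$$
\theta=(N/N_0)\,\theta_0+\psi,\qquad \lambda_K=\lambda-d\psi/N ,
$$
so that $\alpha=\lambda_K+d\theta/N$. Near $K'$, formula \eqref{product} gives
$$
\lambda_K=w^*\lambda'+(s-1/k)\,d\theta'/N' .
$$
This form is smooth across $D$, since $s-1/k=-\pi|z|^2$. Then $d\theta=N(\alpha-\lambda_K)$ is smooth across $D$, and so is $\theta$.

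Near $\Delta$ the Liouville field of $\lambda_K$ is $Z$, whose flow locally preserves $K$. Near the other points of $K$ we have $\lambda_K=w^*\lambda'+\mu$, where $\mu$ is a form in the fibre variables whose restriction to each ray is zero. The Liouville field is the sum of those of $\lambda'$ and $\mu$. The first preserves $K'$. The second is tangent to the rays and vanishes at the centre. Thus the compact set $K$ is locally invariant, and hence invariant.
\end{proof}

\section{Lower bounds for the length of Hamiltonian flows}

\subsection*{Restriction of a Hamiltonian to a tame set}

The next statement is a version of the classical fact that a Sobolev function is continuous on a generic skeleton of dimension less than $p$, cf. \cite{Wh}.

\begin{prop}\label{trace}
Let $K\subset M$ be $n$-tame and let $n<p<\infty$. There is a constant $C$ such that for every normalized Hamiltonian $H$ some $g\in\Ham(M)$ satisfies
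$$
\int_0^1\max_{g(K)}|H_t|\,dt\le C\int_0^1\|\nabla H_t\|_{L^p}\,dt .
$$
\end{prop}

\begin{proof}
Choose functions $u_1,\dots,u_d$ whose differentials span every cotangent space of $M$. Let $g_a$ be the time-one map of $\sum a_iu_i$, with $a$ uniformly distributed in a small ball of $\R^d$. The maps $a\mapsto g_a^{-1}(y)$ are submersions, uniformly in $y$. Hence the law of $g_a^{-1}(y)$ has a density bounded independently of $y$. The maps $g_a$ are also uniformly bi-Lipschitz. Fix $\eta$ with $0<\eta<p-n$. By \eqref{volume},
\begin{equation}\label{prob}
\mathbb P\big\{\dist(y,g_aK)<\rho\big\}\le C\rho^{\,n-\eta}\qquad\text{for all }y\in M .
\end{equation}

Let $u$ be a smooth function with zero mean. Put $\rho_j=2^{-j}\rho_0$, where $\rho_0$ is small and fixed, and let $\bar u_j(x)$ be the mean of $u$ over the ball $B(x,\rho_j)$. The Poincar\'e inequality gives $\max|\bar u_0|\le C\|\nabla u\|_{L^p}$ and
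$$
\max_{g_aK}|\bar u_{j+1}-\bar u_j|^p\le C\rho_j^{\,p-2n}\int_{\dist(y,g_aK)<\rho_j}|\nabla u(y)|^p\,dy .
$$
By \eqref{prob}, the expectation of the right side is at most $C\rho_j^{\,p-n-\eta}\|\nabla u\|_{L^p}^p$. Since $\bar u_j\to u$ uniformly, taking $p$th roots and summing over $j$ yields
$$
\mathbb E\max_{g_aK}|u|\le C\|\nabla u\|_{L^p}.
$$
Apply this to $u=H_t$ and integrate in $t$. Then choose $a$ for which the integral does not exceed its expectation.
\end{proof}

\subsection*{The spectral estimate and the diameter}

\begin{thm}\label{main}
Let $(M^{2n},\omega)$ be closed and rational, and let $n<p\le\infty$. For every $\eps>0$ there is $C_\eps$ such that
$$
|c(\tphi)|\le\eps+C_\eps\|\tphi\|_p\qquad\text{for all }\tphi\in\tHam(M).
$$
In particular,
$$
|\bar c(\tphi)|\le C_1\|\tphi\|_p\qquad\text{and}\qquad \gamma(\phi)\le2\eps+2C_\eps\|\phi\|_p .
$$
\end{thm}

\begin{proof}
By H\"older's inequality we may take $p<\infty$. After rescaling $\omega$ we may take $[\omega]$ integral, so that a bundle $(P,\alpha)$ with curvature $\omega$ exists. Let $K$ be given by Theorem \ref{rigid}.

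Let a normalized Hamiltonian $H$ generate $\tphi$, and choose $g$ by Proposition \ref{trace}. Take a smooth function $b(t)>\max_{g(K)}H_t$. Then $H_t-b(t)<0$ on a neighbourhood of $g(K)$ which does not depend on $t$. Hence $H_t-b(t)\le F$ for some time-independent $F\ge0$ vanishing near $g(K)$. By Theorems \ref{spec} and \ref{rigid},
$$
c(H)\le\int_0^1b\,dt+c(F)=\int_0^1b\,dt+c(F\circ g)\le\int_0^1b\,dt+\eps .
$$
Taking the infimum over $b$ and then over $H$, we get $c(\tphi)\le\eps+C_\eps\|\tphi\|_p$. The lower bound follows from $c(\tphi)\ge-c(\tphi^{-1})$.

To estimate $\bar c$, apply the inequality with $\eps=1$ to $\tphi^k$ and divide by $k$. To estimate $\gamma$, add the inequalities for $\tphi$ and $\tphi^{-1}$ and take the infimum over the lifts of $\phi$.
\end{proof}

\begin{cor}\label{diam}
Let $(M^{2n},\omega)$ be closed and rational, and let $p>n$.

a) The group $\tHam(M)$ has infinite $L^p$-diameter.

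b) If $\bar c$ descends to $\Ham(M)$, or if $\gamma$ is unbounded, then $\Ham(M)$ has infinite $L^p$-diameter.

c) In particular, $\Ham(M)$ has infinite $L^p$-diameter if $M$ is one of the following:
\begin{itemize}
\item $\CP^n$, or the monotone $S^2\times S^2$;
\item a projective K3 surface, or a minimal projective surface of general type;
\item a projective Calabi--Yau threefold;
\item a smooth hypersurface of degree at least $n+3$ in $\CP^{n+1}$.
\end{itemize}
Here projective varieties carry the K\"ahler forms induced by their embeddings.
\end{cor}

\begin{proof}
Let $F\ge0$ be supported in a displaceable ball and have mean $1$. Let $\tphi_t$ be its flow. By Theorem \ref{spec}, $0\le c(tF)\le e(\supp F)$ for $t\ge0$, while $c(\tphi_t)=c(tF)-t$. Thus $\bar c(\tphi_t)=-t$, and $\|\tphi_t\|_p\ge t/C_1$. This proves a).

If $\bar c$ descends, the same bound holds for every lift of $\phi_t$, so $\|\phi_t\|_p\ge t/C_1$. The case of unbounded $\gamma$ is immediate from Theorem \ref{main}.

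The invariant $\bar c$ descends for $\CP^n$ and the monotone $S^2\times S^2$ by \cite{EP1}. By \cite[\S1]{McD} it also descends for minimal four-manifolds other than rational and ruled surfaces, for Calabi--Yau threefolds, and for negatively monotone manifolds. These cases cover the list in c).
\end{proof}

\subsection*{Sharpness of the exponent}

\begin{prop}
a) Let $M$ be closed and rational, and let $1\le p<n$. Then $c$ is unbounded on every $L^p$-ball around the identity in $\tHam(M)$.

b) For $n\ge2$, the Entov--Polterovich quasimorphism $\bar c$ on $\Ham(\CP^n)$ is Lipschitz in the $L^p$-metric if and only if $p>n$.
\end{prop}

\begin{proof}
a) Take $K$ from Theorem \ref{rigid} with $\eps=1$. Let $F_\rho:M\to[0,1]$ be equal to $1$ near $K$, be supported in $K_\rho$, and satisfy $|\nabla F_\rho|\le C/\rho$. By \eqref{volume}, both the mean of $F_\rho$ and $\|\nabla F_\rho\|_{L^p}$ tend to zero with $\rho$. On the other hand, for every $A>0$,
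$$
A=c(A)\le c(AF_\rho)+c(A(1-F_\rho))\le c(AF_\rho)+1 .
$$
Fix a large $A$, normalize $AF_\rho$, and let $\rho\to0$.

b) A homogeneous quasimorphism bounded by $C\|\cdot\|_p$ is Lipschitz up to an additive constant. To remove the constant, let $K$ be the Clifford torus, which is a stem and hence superheavy \cite{EP2}. Let $H$ be normalized. As in the proof of Theorem \ref{main}, Proposition \ref{trace} gives $|\bar c(\phi_H)|\le C\int_0^1\|\nabla H_t\|_{L^p}\,dt$ for $p>n$. This bound at the identity, $|\bar c(\phi)|\le C\|\phi\|_p$, is the sense in which we call a quasimorphism Lipschitz.

For $p\le n$, take a logarithmic cutoff $F_\rho$ which equals $1$ on $K_\rho$ and $0$ outside $K_{\sqrt\rho}$. Since $K$ has codimension $n\ge2$,
$$
\int|\nabla F_\rho|^n\le C|\log\rho|^{1-n}\to0 .
$$
The mean of $F_\rho$ also tends to zero. By superheaviness, the value of $\bar c$ on the time-one map of $AF_\rho$ tends to $A$, while the $L^p$-norm of this map tends to zero.
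\end{proof}

\begin{remark}\upshape
In dimension four the threshold is the kinetic energy exponent $p=2$. Thus $\Ham(\CP^2)$ has infinite diameter for every $p>2$, whereas the Entov--Polterovich quasimorphism is unbounded on arbitrarily small $L^2$-balls.
\end{remark}

Rationality of $[\omega]$ is used only in the construction of $K$. The hypotheses of Corollary \ref{diam} b) serve only to pass from the universal cover to the group. We expect that neither restriction is necessary.

\begin{conjecture}
For every closed symplectic manifold $M^{2n}$ and every $p>n$, the group $\Ham(M)$ has infinite $L^p$-diameter.
\end{conjecture}

\end{document}
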